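\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Hk}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\zz}{\mathfrak Z}
\newcommand{\bs}{\backslash}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}\newcommand{\bE}{\mathbf E}
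\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bO}{\mathbf O}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}

\title[Finite multiplicities in positive characteristic]{Finite multiplicity theorem for spherical varieties over a local field of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over a local field of characteristic $p>2$, and let $H\bs G$ be a spherical variety with tame generic stabilizer. For quasi-split $G$, this means that the generic stabilizer in a Borel subgroup is smooth and that its number of components is prime to $p$. We prove that $\Hom_H(\pi,1)$ is finite dimensional for every irreducible smooth representation $\pi$ of $G$, complex or $\ell$-modular. The variety need not be symmetric, affine or wavefront. We deduce this from a finite generation theorem over the integral Bernstein center.
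\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\F$ be a local field of characteristic $p>2$. Let $\bG$ be a connected reductive group over $\F$, let $\bH$ be a smooth closed subgroup, and put $\bX=\bH\bs\bG$. Fix a minimal parabolic $\F$-subgroup $\bP=\bM\bU$. Plain letters denote $\F$-points.

\begin{definition}\label{tame}
We call $\bX$ \emph{tame spherical} if $\bP$ has an open orbit on $\bX$, and the scheme-theoretic stabilizer $\bS\subset\bP$ of a geometric point of this orbit has the following properties: it is smooth, its number of components is prime to $p$, and its unipotent radical is $\bS\cap\bU$.
\end{definition}

For quasi-split $\bG$ the last property follows from the other two. In characteristic zero all three would be automatic. We prove the following theorem.

\begin{theorem}\label{goal}
Let $\bX$ be tame spherical. Let $\pi$ be a finitely generated admissible representation of $G$ over a field $C$ of characteristic different from $p$. Then
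$$\dim_C\Hom_H(\pi,C)<\infty.$$
The same holds for $\Hom_H(\pi,\chi\circ\kappa)$, where $\kappa$ is a homomorphism from $\bH$ to an $\F$-torus and $\chi$ is a smooth character of the $\F$-points of this torus.
\end{theorem}

It comes from a statement with integral coefficients. Fix a prime $\ell\ne p$. Let $\zz$ be the center of the category of smooth $\Z_\ell[G]$-modules, and let $\cM(H\bs G)$ be the module of smooth compactly supported $\Z_\ell$-valued measures on $H\bs G$. For unimodular $H$ this is the Schwartz space.

\begin{theorem}\label{fg}
Let $\bX$ be tame spherical and let $K\subset G$ be an open pro-$p$ subgroup. Then $\cM(H\bs G)^K$ is a finitely generated $\zz$-module.
\end{theorem}

\begin{corollary}\label{homology}
For $\bX$ and $\pi$ as in Theorem \ref{goal}, all the homology spaces $H_i(H,\pi)$ are finite dimensional.
\end{corollary}

\emph{Remarks.}
\begin{enumerate}
\item Take any spherical subgroup of a split reductive group over a number field. By spreading out its generic stabilizer, one sees that its reduction at almost every prime is tame spherical. This includes varieties which are not wavefront, such as $\mathrm{GL}_n\bs\mathrm{SO}_{2n+1}$.
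\item Aizenbud, Avni and Gourevitch conjecture, in every characteristic, that multiplicities are finite whenever $H\bs G/P$ is finite \cite[\S2.3]{AAG}. We prove this for tame pairs and leave the other pairs open. An open geometric orbit does not by itself make $H\bs G/P$ finite, as the graph of Frobenius in $\mathrm{PGL}_2\times\mathrm{PGL}_2$ shows.
\item The assumption $p\neq2$ is used only in Lemma \ref{LST}.
\end{enumerate}

\subsection{Sketch of Proof}

Let $\bA$ be the maximal split torus of $\bM$, and let $\varpi$ be a uniformizer. Up to translation by a compact set, $X$ is covered by finitely many cones in $A$-orbits. When a point goes to infinity in such a cone, its stabilizer converges to a smooth group $\bL$. This group is transversal to $\bP$ and is normalized by a cocharacter $\lambda$ pointing along the cone. We prove these facts directly, without resolution of singularities.

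The main step is to show that $\lambda(\varpi)$, as an operator on $\cM(L\bs G)^K$, is integral over $\zz$. An equation of integral dependence involves only finitely many elements of $L$. It therefore gives a recurrence relation near infinity in $H\bs G$, and finite generation follows.

For a wavefront variety $\lambda$ acts through the center of a Levi subgroup, which explains the integrality. In general it does not, and we argue globally. We realize $\F$ as the completion of a function field at two places $v,w$. Then we form a theta series from an arbitrary test function at $v$ and an Iwahori-invariant one at $w$. Its cuspidal component along a parabolic subgroup $\bQ$ is a sum over rational $\bQ$-orbits, which are of two kinds.
\begin{itemize}
\item On an orbit of the first kind, $\lambda$ does act through the center of the Levi quotient. This gives a polynomial relation at $v$ which is independent of the level at the other places.
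\item An orbit of the second kind contributes zero. Along a torus at $w$, the corresponding period satisfies a recurrence relation, because the representation at $w$ is a quotient of a principal series. By cuspidality the period is also supported in a cone. Hence it vanishes.
\end{itemize}
So a single polynomial kills all the theta series, and therefore it kills the test function at $v$.

\subsection{Related Results}

Over the real numbers, finiteness of multiplicities is due to Kobayashi and Oshima \cite{KO}. Over non-archimedean fields, with complex coefficients, Delorme \cite{Del} proved it for symmetric spaces and certain spaces induced from them, in characteristic different from $2$. Sakellaridis and Venkatesh \cite{SV} proved it for wavefront varieties of split groups in characteristic zero. The multiplicity one theorems of \cite{AGRS} were extended to positive characteristic in \cite{AAG,Me1,Me2}. Those papers treat particular pairs, and \cite{Me1} was the starting point of this one. The link between finite multiplicities and finite generation appears in \cite{AAG}. The group case of Theorem \ref{fg} is the theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM}, which we use.

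Several ideas below are borrowed. Recurrence relations coming from boundary degenerations are used in \cite[\S5]{SV}. Section \ref{geometry} adapts the local structure theorem \cite{BLV,Kn,KK} and the weak Cartan decomposition \cite{SV,KK}. The reduction to rank one in Proposition \ref{star} follows a method of Matsuki, as in \cite{KZ}. Proving that a cuspidal period vanishes by an obstruction at one place is the method of \cite{AGR}. Poincar\'e series with prescribed local components and periods are used in \cite{PS,GL}.

\section{Preliminaries}

We use the language of $l$-spaces and $l$-sheaves of \cite{BZ}. Characters and cocharacters are defined over the ground field unless we say otherwise. We write $q$ for the order of the residue field and $\Aff^r$ for affine space. We fix an embedding $\Z_\ell\subset\C$.

\begin{notation}
Let $\Hk$ be the Hecke algebra of $G$ over $\Z_\ell$, and let $e_K$ be the idempotent of an open pro-$p$ subgroup $K$. The ring $\zz$ acts on $\Hk$ by bimodule endomorphisms. For a closed subgroup $L\subset G$, let $I(L)$ be the span of the elements $lh-h$ with $l\in L$ and $h\in\Hk$. Thus $\cM(L\bs G)=\Hk/I(L)$.

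If $L$ is unimodular, we view $h$ as a function and put $h^L(g)=\int_Lh(lg)\,dl$. Then $h\in I(L)$ if and only if $h^L=0$.
\end{notation}

\begin{theorem}[see {\cite[\S\S1,4]{DHKM}}]\label{center}
Let $K\subset G$ be an open pro-$p$ subgroup.
\begin{enumerate}
\item If $V$ is a finitely generated smooth $\Z_\ell[G]$-module, then $V^K$ is a finitely generated $\zz$-module.
\item Let $Q$ be a parabolic subgroup and let $m$ be a central element of its Levi quotient $M_Q$. There is a monic $\Phi\in\zz[t]$ such that $\Phi(\sigma(m))$ kills $(\Ind_Q^G\sigma)^K$ for every smooth $\Z_\ell[M_Q]$-module $\sigma$.
\end{enumerate}
\end{theorem}

The second part expresses the fact that, in bounded depth, the center for $M_Q$ is finite over the center for $G$.

\begin{theorem}[Localization principle, see {\cite[6.9, 6.15]{BZ}}]\label{loc}
Let a linear algebraic $\F$-group $\bN$ act on a variety $\bY$. Let $\mathcal F$ be an $N$-equivariant $l$-sheaf of complex vector spaces on $Y$. Suppose that $(\mathcal F_y\otimes\delta)_{N_y}=0$ for every $y\in Y$ and every positive character $\delta$ of $N_y$. Then the space of compactly supported sections of $\mathcal F$ has zero $N$-coinvariants.
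\end{theorem}

\begin{notation}
For an affine group scheme $\bN$ of finite type over a field, $\bN^\natural$ denotes its largest smooth connected subgroup. Its formation commutes with separable field extensions \cite[C.4.1]{CGP}.
\end{notation}

The next proposition collects standard facts which hold over any field $k$. For the conjugacy statement see \cite[C.2.3]{CGP}.

\begin{proposition}\label{groups}
Let $\bN$ be a smooth connected subgroup of a reductive $k$-group $\bG$.
\begin{enumerate}
\item The maximal split tori of $\bN$ are conjugate under $\bN(k)$. A character which is trivial on one of them is trivial.
\item (Chevalley) The group $\bN$ is the common stabilizer of finitely many lines in representations of $\bG$, which can be chosen so that their characters generate $X^*(\bN)$. In particular, the common kernel of all characters of $\bN$ is the stabilizer of a vector.
\item (Rosenlicht) An invertible function on a geometrically integral $\bN$-variety is an eigenfunction of $\bN$.
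\end{enumerate}
\end{proposition}

Now let $k$ be a global function field with ring of adeles $\A$.

\begin{theorem}[Harder, see {\cite[I.2.9]{MW}}]\label{harder}
Let $\bG$ be a connected reductive $k$-group. The cuspidal functions on $\bG(k)\bs\bG(\A)$ which are invariant under a given compact open subgroup all vanish outside one set, compact modulo the center.
\end{theorem}

\begin{notation}
For a parabolic $k$-subgroup $\bQ=\bM_Q\bU_Q$, let $\cC_Q$ be the space of smooth compactly supported functions $\varphi$ on $\bU_Q(\A)\bM_Q(k)\bs\bG(\A)$ such that $m\mapsto\varphi(mg)$ is cuspidal on $\bM_Q(\A)$ for every $g$.
\end{notation}

\begin{corollary}\label{components}
Let $\Theta$ be a function on $\bG(k)\bs\bG(\A)$, invariant under a compact open subgroup $K'$. If $\int_{\bQ(k)\bs\bG(\A)}\Theta\varphi=0$ for all $\bQ$ and all $\varphi\in\cC_Q$, then $\Theta=0$.
\end{corollary}
\begin{proof}
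Otherwise choose a minimal $\bQ$ for which the constant term $\Theta_Q$ is non-zero, say at $g$. Then $\Theta_Q$ is cuspidal. By Theorem \ref{harder}, the restriction of $\overline{\Theta_Q}$ to $\bU_Q(\A)\bM_Q(\A)^1gK'$ lies in $\cC_Q$. Its pairing with $\Theta$ is positive.
\end{proof}

\section{Reformulations of the Problem}

This section reduces the results of the introduction to the following statement.

\begin{theorem}[Main Theorem]\label{main}
Let $\bL\subset\bG$ be a smooth subgroup with $\Lie\bL+\Lie\bP=\Lie\bG$, and let $\lambda$ be a cocharacter of $\bP$ normalizing $\bL$. For every open pro-$p$ subgroup $K$ there is a monic $\Phi\in\zz[t]$ with
$$\Phi(\lambda(\varpi))\,e_K\in I(L).$$
\end{theorem}

The reduction uses a description of $X$ at infinity, whose proof is postponed to Section \ref{geometry}.

\begin{theorem}\label{infinity}
Let $\bX$ be tame spherical, with $\bH$ connected. There are a compact set $\Omega\subset G$ and finitely many data $(x;\lambda_1,\dots,\lambda_r)$, with $x\in X$ and $\lambda_i\in X_*(\bA)$, with the following properties. Write $a(t)=\prod\lambda_i(t_i)$ and $a_m=a(\varpi^{m_1},\dots,\varpi^{m_r})$.
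\begin{enumerate}
\item The sets $xa_m\Omega$, for all the data and all $m\in\Z_{\ge0}^r$, cover $X$.
\item For each datum there is a closed subgroup scheme $\cL\subset\bG\times\Aff^r$, smooth over $\Aff^r$, whose fiber at $t\in\Gm^r$ is the stabilizer of $xa(t)$. Every fiber satisfies $\Lie\cL_t+\Lie\bP=\Lie\bG$. If $t_i=0$, then $\lambda_i$ normalizes $\cL_t$.
\end{enumerate}
\end{theorem}

\begin{proposition}
Theorems \ref{main} and \ref{infinity} imply Theorem \ref{fg}.
\end{proposition}
\begin{proof}
Passing to $\bH^\circ$ preserves tameness, and $\cM(H\bs G)$ is a quotient of $\cM(H^\circ\bs G)$. So we assume that $\bH$ is connected. For $y\in H\bs G$ and $h\in\Hk$, let $yh$ be the push-forward of $h$ under $g\mapsto yg$. The module $\cM(H\bs G)^K$ is spanned by the measures $ye_K$.

Choose an open subgroup $K'\subset\bigcap_{\omega\in\Omega}\omega K\omega^{-1}$. If $y=xa_m\omega$, then $ye_K=\delta_m\cdot e_{K'}\omega e_K$, where $\delta_m=xa_me_{K'}$. By Theorem \ref{center}(1), $e_{K'}\Hk e_K$ is finite over $\zz$. It thus suffices to prove, for each datum, that all but finitely many $\delta_m$ lie in the $\zz$-span of the $\delta_{m'}$ with $\sum m'_i<\sum m_i$.

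Suppose that there are infinitely many exceptions $m$. Choose a sequence of them in which every coordinate is constant or tends to infinity, say with $m_1\to\infty$. Then $(\varpi^{m_i})_i$ converges to a point $z$ with $z_1=0$. Theorem \ref{main} for $\cL_z$ and $\lambda_1$ gives an identity
$$\Big(\lambda_1(\varpi)^d+\sum_{j<d}c_j\lambda_1(\varpi)^j\Big)e_{K'}=\sum_\alpha(l_\alpha-1)h_\alpha ,$$
with $c_j\in\zz$, $l_\alpha\in\cL_z(\F)$ and $h_\alpha\in\Hk$.

Put $\epsilon=(1,0,\dots,0)$ and $y_m=xa_{m-d\epsilon}$. Since $\cL$ is smooth, each $l_\alpha$ is a limit of elements of $G$ fixing $y_m$. Since $h_\alpha$ is smooth, $y_m(l_\alpha-1)h_\alpha=0$ far enough along the sequence. For such $m$ we get $\delta_m=-\sum_{j<d}c_j\delta_{m-(d-j)\epsilon}$, a contradiction.
\end{proof}

\begin{proposition}
Theorem \ref{fg} implies Theorem \ref{goal} and Corollary \ref{homology}.
\end{proposition}
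\begin{proof}
After enlarging $C$, we may assume that it is a $\Z_\ell$-algebra for some $\ell\neq p$. Choose $K$ such that $\pi^K$ generates $\pi$, and let $\xi_1,\dots,\xi_n$ generate $\cM(H\bs G)^K$ over $\zz$. Then $\pi_H=\cM(H\bs G)\otimes_\Hk\pi$ is spanned by the finite dimensional spaces $\xi_i\otimes\pi^K$.

Given $\kappa:\bH\to\bD$ and $\chi$, apply this to the representation $\pi\boxtimes\chi^{-1}$ and to the graph of $\kappa$ in $\bG\times\bD$. The graph has the same generic stabilizer as $\bH$.

By Shapiro's lemma, $H_i(H,\pi)=\mathrm{Tor}_i^{\Hk\otimes C}(\cM(H\bs G)\otimes C,\pi)$. Only a direct summand of $\cM(H\bs G)\otimes C$ of bounded depth contributes, and it is finitely generated by Theorem \ref{fg}. The category of smooth representations is locally noetherian \cite{DHKM}. So this summand has a resolution by finitely generated projective modules, and the corollary follows from the admissibility of $\pi$.
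\end{proof}

\section{Proof of the Main Theorem}

We may assume that $\bL$ is connected. If $\lambda$ takes values in $\bL$, take $\Phi=t-1$. From now on we assume that it does not.

\begin{notation}
Put $\bN=\bL\cdot\lambda(\Gm)$. This is a smooth connected group, and there is a character $\nu$ of $\bN$ with kernel $\bL$ and $\langle\nu,\lambda\rangle>0$. Let $\bR\subset\bL$ be the common kernel of all characters of $\bN$, so that $\bD=\bN/\bR$ is a split torus. Choose a split torus $\bT\subset\bN$ mapping onto $\bD$.
\end{notation}

The group $\bR$ need not be smooth. The modulus character of $N$ is the absolute value of an algebraic character, so the normal subgroup $R$ is unimodular.

\subsection{Restriction of the Possible Stabilizers}

\begin{proposition}\label{star}
Every point of $G/P$ is fixed by a cocharacter $\mu$ of $\bN$ with $\langle\nu,\mu\rangle\ne0$.
\end{proposition}
\begin{proof}
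Let $\Sigma$ be the set of points with this property. It is $N$-stable and contains the base point, whose orbit is open by transversality.

For a simple relative root $\alpha$, call the fibers of $G/P\to G/P_\alpha$ \emph{lines}. We claim that if $\Sigma$ contains a non-empty open subset of a line, then it contains the line. Granting this, if $\Sigma$ contains an open set $O$, then it contains the open set $OP_\alpha/P$. Since $G$ is a finite product of groups $P_\alpha$, the proposition follows.

Let $Y$ be such a line, with stabilizer $\bP'\subset\bG$. Put $\bN'=(\bN\cap\bP')^\natural$ and choose a maximal split torus $\bT'\subset\bN'$. By Proposition \ref{groups}(1), every point of $\Sigma\cap Y$ is $N'$-conjugate to a point fixed by some $\mu\in X_*(\bT')$ with $\langle\nu,\mu\rangle\ne0$. If one such $\mu$ acts trivially on $Y$, we are done.

Otherwise, since $Y$ is the flag space of a group of relative rank one, all such $\mu$ have the same two fixed points $b_+,b_-$. Thus $\Sigma\cap Y=N'b_+\cup N'b_-$. By Baire's theorem one of these orbits is open, say $N'b_+$. The translates under $\mu(\F^\times)$ of any neighborhood of $b_+$ cover $Y\setminus\{b_-\}$. Hence $Y\subset\Sigma$.
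\end{proof}

\subsection{Introducing a Global Field}

The group $\bG$ has a model over a global field $k_0\subset\F$ whose completion is $\F$ (see \cite[\S3.5]{GGM}). Consider the following data:
\begin{itemize}
\item the smooth connected group $\bN\subset\bG$, together with a maximal torus;
\item the maps $\bT\to\bN\to\bD$, the character $\nu$ of $\bD$, and the factorization of $\det\Ad_{\bN}$ through $\bD$;
\item a vector $e$ with stabilizer $\bR$ in a right $\bG$-module $W$;
\item the parabolic subgroup $\bP$ transversal to $\bN$, and the cocharacter $\lambda$ of $\bN\cap\bP$.
\end{itemize}
They spread out, with the stated properties, over the spectrum $\bB$ of a finitely generated $k_0$-subalgebra of $\F$. As $\F/k_0$ is separable, we may take $\bB$ smooth. The original data form the fiber at a point $s_0\in\bB(\F)$. The proof of Proposition \ref{star} applies to the fiber at every $s\in\bB(\F)$.

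Call $s$ \emph{algebraic} if it is defined over a finite extension of $k_0$ inside $\F$. By Hensel's lemma, such points are dense.

\begin{claim}\label{claim}
There are a monic $\Phi\in\zz[t]$ and cocharacters $\mu_1,\dots,\mu_n$ of $\bT$, with each $\langle\nu,\mu_j\rangle$ a positive multiple of $\langle\nu,\lambda\rangle$, such that for every algebraic $s$
$$h_s:=\prod_j\Phi(\mu_{j,s}(\varpi))\,e_K\in I(R_s).$$
\end{claim}

\begin{proof}[Proof that the claim implies Theorem \ref{main}]
The group $N_s/R_s$ injects continuously into $D$. So $h_s\in I(R_s)$ if and only if
$$\int_{N_s}h_s(ng)\beta(n)\,dn=0$$
for all $g\in G$ and all locally constant functions $\beta$ on $D$. Normalize $dn$ by a relative invariant volume form. The element $h_s$ is locally constant in $s$, and the family $\bN_s$ is smooth. Hence, for fixed $g$ and $\beta$, the integral is locally constant in $s$. It follows that $h_{s_0}\in I(R)\subset I(L)$.

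Modulo $L$, each $\mu_j(\varpi)$ is a positive power of $\lambda(\varpi)$. So modulo $I(L)$ the element $h_{s_0}$ is a monic polynomial in $\lambda(\varpi)$ applied to $e_K$.
\end{proof}

Fix an algebraic $s$ and drop it from the notation. Take a field of definition of $s$, and let $k$ be a separable quadratic extension of it in which the place given by $\F$ splits into two places $v,w$. Then $k_v=k_w=\F$, and Proposition \ref{star} holds at $w$.

\subsection{Stratification of a Theta Series}

Let $h\in\Hk e_K$. Let $f_w$ be the characteristic function of $\bR(k_w)I_w$, where $I_w$ is an Iwahori subgroup of $\bG(k_w)$. Let $f'$ be a Schwartz function on $W(\A^{v,w})$. Put
$$f_h(g)=h^R(g_v)\,f_w(g_w)\,f'(eg^{v,w}),\qquad
\Theta_h(g)=\sum_{\gamma\in\bR(k)\bs\bG(k)}f_h(\gamma g).$$
The function $f_h$ is left $\bR(\A)$-invariant. The sum is locally finite, since $W(k)$ is discrete in $W(\A)$.

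\begin{lemma}\label{inj}
If $\Theta_h=0$ for every $f'$, then $h\in I(R)$.
\end{lemma}
\begin{proof}
Fix $g\in\bG(k_v)$. Let $f'$ be the characteristic function of a small compact open neighborhood of $e$. Then only the trivial coset contributes, and $\Theta_h(g)=h^R(g)$.
\end{proof}

For a parabolic $k$-subgroup $\bQ$ and $\varphi\in\cC_Q$, put
$$B_Q(h,\varphi)=\int_{(\bR\cap\bQ)(k)\bs\bG(\A)}f_h(g)\varphi(g)\,dg .$$
The function $\varphi$ has compact support on $\bQ(k)\bs\bG(\A)$. Unfolding therefore gives the absolutely convergent expansion
\begin{equation}\label{unfold}
\int_{\bQ(k)\bs\bG(\A)}\Theta_h\varphi=\sum_{\gamma\in\bR(k)\bs\bG(k)/\bQ(k)}B_{\gamma Q\gamma^{-1}}\big(h,\varphi(\gamma^{-1}\,\cdot\,)\big).
\end{equation}

\begin{definition}
We say that $\bQ$ is of \emph{central type} if $\bN\cap\bQ$ has a cocharacter $\mu$, defined over $k$, such that $\langle\nu,\mu\rangle\neq0$ and the image of $\mu$ in $\bQ/\bU_Q$ is central.
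\end{definition}

\begin{proposition}\label{first}
There are $\Phi$ and $\mu_1,\dots,\mu_n$ of the form required in Claim \ref{claim}, independent of $s$ and $f'$, with the following property. For each $\bQ$ of central type there is $j$ such that $B_Q(\Phi(\mu_j(\varpi))h,\varphi)=0$ for all $h$ and $\varphi$.
\end{proposition}

\begin{proposition}\label{second}
If $\bQ$ is not of central type, then $B_Q=0$.
\end{proposition}

\begin{proof}[Proof of Claim \ref{claim}]
The factors defining $h_s$ commute. By the two propositions, every term of (\ref{unfold}) vanishes for $h=h_s$. Corollary \ref{components} gives $\Theta_{h_s}=0$ for all $f'$, and Lemma \ref{inj} applies.
\end{proof}

\subsection{Handling an Orbit of Central Type}

\begin{proof}[Proof of Proposition \ref{first}]
Measure a cocharacter by the largest absolute value of its weights in a fixed faithful representation of $\bG$. The word \emph{bounded} will mean bounded independently of $s$ and $\bQ$.

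\emph{Step 1. The cocharacter $\mu$ can be chosen bounded.}
Start with any $\mu$ as in the definition, and let $\bT'$ be a maximal $k$-torus of $\bN$ containing it. Let $V$ be the group of geometric cocharacters of $\bT'$ which kill every $\bT'$-weight of $\Lie\bG$ killed by $\mu$. It is Galois stable, and $\nu$ is non-zero on it. Its elements centralize $Z_{\bG}(\mu)$, which contains a Levi subgroup of $\bQ$. So they lie in the center of that Levi subgroup.

Up to isomorphism, the geometric cocharacter lattice of $\bT'$, with its weights and its map to $X_*(\bD)$, is independent of $s$. So there are finitely many possibilities for $V$, and $V$ contains a bounded element on which $\nu$ is positive. Replace $\mu$ by a fixed positive multiple of the sum of the Galois orbit of this element. For a suitable multiple, $\langle\nu,\lambda\rangle$ divides $\langle\nu,\mu\rangle$, and the image of $\mu$ in $X_*(\bD)$ lifts to $X_*(\bT)$.

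Only finitely many images occur, and we let $\mu_1,\dots,\mu_n$ be lifts of them. Put $m=\mu(\varpi)\in\bG(k_v)$. Then $m\in\mu_j(\varpi)R$ for some $j$.

\emph{Step 2. For a bounded integer $d$,}
\begin{equation}\label{adj}
B_Q(\mu_j(\varpi)h,\varphi)=q^dB_Q(h,\varphi(m\,\cdot\,)).
\end{equation}
Let $\bE$ be the Zariski closure of $(\bR\cap\bQ)(k)$. It is normalized by $\mu$. The commutator group $\bZ=[\mu(\Gm),\bE]$ is a smooth connected subgroup of $\bE\cap\bU_Q$, normalized by $\bE$ and $\mu$. Being unipotent, it has compact quotient $\bZ(k)\bs\bZ(\A)$ by \cite[IV.1.3]{Oe}.

So $J=\bZ(\A)\bE(k)$ is a closed subgroup of $\bG(\A)$ with the cocompact lattice $\bE(k)$. In particular it is unimodular. The function $f_h\varphi$ is left $J$-invariant, so $B_Q$ is a constant multiple of an integral over $J\bs\bG(\A)$. The element $m$ normalizes $J$. Left translation by $m$ scales the measure on $J\bs\bG(\A)$ by $|\det(\Ad(m)|_{\Lie\bZ})|^{\pm1}$. Finally,
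$$(\mu_j(\varpi)h)^R(g)=|\det\Ad_{\bN}(m)|^{\pm1}\,h^R(m^{-1}g).$$
Both factors are bounded powers of $q$, which proves (\ref{adj}).

\emph{Step 3.}
As a representation of $\bG(k_v)$, the space $\cC_Q$ is parabolically induced from a smooth representation $\sigma$ of $\bM_Q(k_v)$. The operator $\varphi\mapsto\varphi(m\,\cdot\,)$ is induced by $\sigma(m)$. Since $h$ is right $K$-invariant, we may take $\varphi$ to be $K$-invariant. By Theorem \ref{center}(2), the operator $q^d\sigma(m)$ on $\cC_Q^K$ is killed by a monic polynomial over $\zz$.

There are finitely many triples $(\bQ_{k_v},m,d)$ up to $G$-conjugacy, so one polynomial serves for all of them. The form $B_Q$ is $G$-invariant. Hence the adjoint of an element of $\zz$ is its image under the involution of $\zz$ induced by $g\mapsto g^{-1}$. Apply this involution to the coefficients of the polynomial, and call the result $\Phi$. By (\ref{adj}) it has the required property.
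\end{proof}

\subsection{Handling the Other Orbits}

\begin{proof}[Proof of Proposition \ref{second}]
Put $\bN'=(\bN\cap\bQ)^\natural$. Let $\bR'\subset\bR$ be the common kernel of the characters of $\bN'$, and put $\bD'=\bN'/\bR'$. We identify $\bM_Q$ with $\bQ/\bU_Q$.

\emph{Step 1. Reduction to a period of a cusp form.}
The group $\bR'(\A)$ is unimodular. By Proposition \ref{groups}(2) it is the stabilizer of a rational vector. So $\bR'(k)\bs\bR'(\A)$ is closed in $\bQ(k)\bs\bQ(\A)$, and $(\bR\cap\bQ)(k)/\bR'(k)$ acts properly discontinuously on $\bR'(\A)\bs\bG(\A)$. Since $f_h$ is left $\bR'(\A)$-invariant, it is enough to prove that
$$\mathcal P(u):=\int_{\bR'(k)\bs\bR'(\A)}u(r)\,dr$$
vanishes for each of the functions $u(m)=\varphi(mg)$ on $\bM_Q(\A)$.

We may assume that $\varphi$ is $I_w$-invariant. Then $u$ is invariant under an Iwahori subgroup of $\bM_Q(k_w)$. Choose a central subgroup $\Xi\subset\bM_Q(\A)$ which maps isomorphically onto a subgroup of finite index of $\bM_Q(\A)/\bM_Q(\A)^1$. Restrict $u$ to $\bM_Q(\A)^1$ and sum its translates under $\Xi$. This does not change $\mathcal P(u)$.

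Now $u$ is a cusp form on $\Xi\bM_Q(k)\bs\bM_Q(\A)$. By Theorem \ref{harder}, such forms have compact support and make up an admissible unitary representation. So we may assume that $u$ generates an irreducible representation $\Pi$ of $\bM_Q(k_w)$ with an Iwahori-fixed vector. By \cite{Bor,Cas}, $\Pi$ is a quotient of a representation $\Ind\eta$, induced from a character of a minimal parabolic subgroup.

\emph{Step 2. Choice of tori.}
Let $\bT'$ be a maximal split torus of $\bN'$, and let $\bT_c$ be its largest subtorus with central image in $\bM_Q$. As $\bQ$ is not of central type, $\nu$ is trivial on $\bT_c$. Choose subtori $\bT_0\subset\bT_c$ and $\bT_1\subset\bT'$ such that $\bT_0$ and $\bT_c$ have the same image in $\bD'$, and $\bT_0\times\bT_1\to\bD'$ is an isogeny. Let $\Lambda_i\subset\bT_i(k_w)$ be the lattice of values of cocharacters at $\varpi$.

\emph{Step 3. The $\C[\Lambda_1]$-module $\Pi_{\bR'(k_w)}$ is torsion.}
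Consider the closed normal subgroup $N_1=\bR'(k_w)\Lambda_0\Lambda_1$ of $\bN'(k_w)$. Define a character $\theta:N_1\to\C(\Lambda_1)^\times$ which is trivial on $\bR'(k_w)$, tautological on $\Lambda_1$, and equal on $\Lambda_0$ to the central character of $\Ind\eta$. Put $E=\ind_{N_1}^{\bN'(k_w)}\theta^{-1}$. Then $N_1$ acts on $E$ by $\theta^{-1}$, and
$$(\Ind\eta\otimes E)_{\bN'(k_w)}=(\Ind\eta)_{\bR'(k_w)}\otimes_{\C[\Lambda_1]}\C(\Lambda_1).$$

Let $b$ be a minimal parabolic $k_w$-subgroup of $\bM_Q$. Its preimage in $\bQ$ is a minimal parabolic subgroup of $\bG_{k_w}$. By Proposition \ref{star}, this preimage contains a cocharacter $\mu$ of $\bN_{k_w}$ with $\langle\nu,\mu\rangle\ne0$. As $k_w/k$ is separable, $\mu$ takes values in $\bN'_{k_w}$.

A positive power of $\mu(\varpi)$ lies in $N_1$. Its component $t_1\in\Lambda_1$ is non-trivial, because $\nu$ kills $\bR'$ and $\bT_0$. This power fixes $b$, and acts on the stalk of $\Ind\eta\otimes E$ at $b$ by a complex multiple of $t_1^{-1}\in\C(\Lambda_1)$. No such multiple equals $1$. So the left side above vanishes by Theorem \ref{loc}.

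\emph{Step 4. The support of the period.}
For $t\in\Lambda_1$ put $\Psi(t)=\mathcal P(\Pi(t)u)$. Since $\mathcal P$ is $\bR'(k_w)$-invariant, Step 3 shows that $\Psi$ is killed by a non-zero element of $\C[\Lambda_1]$.

Let $\overline{\bN}{}'$ be the image of $\bN'$ in the adjoint group of $\bM_Q$. Choose a maximal $k$-torus of $\bN'$ containing $\bT'$. The kernel of $\bN'\to\overline{\bN}{}'$ is normal, so the largest subtorus of this torus lying in the kernel is geometrically maximal there. Its split part is $\bT_c$. Hence every character of $\bN'$ which is trivial on $\bT_c$ has a power that factors through $\overline{\bN}{}'$.

By Proposition \ref{groups}(2), there are therefore rational $\bN'$-eigenvectors $e_i$, in right modules of the adjoint group, whose characters $\chi_i$ span $X^*(\bT_1)\otimes\mathbb Q$. Adelic heights of non-zero rational vectors are bounded below, and $u$ has compact support. So $\|e_im\|$ is bounded below for $m$ in the support of $u$. For $r\in\bR'(\A)$ we have $\|e_irt\|=|\chi_i(t)|\,\|e_i\|$. Thus $\Psi$ is supported in a set
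$$\{t\in\Lambda_1:\ |\chi_i(t)|\ge c\text{ for all }i\},\qquad c>0.$$

Take a positive combination of the functions $\log|\chi_i|$ which is injective on $\Lambda_1$. If $\Psi\neq0$, this combination has a unique minimum on the support of $\Psi$. Comparing lowest terms shows that no non-zero element of $\C[\Lambda_1]$ kills $\Psi$. Hence $\Psi=0$, and $\mathcal P(u)=\Psi(1)=0$.
\end{proof}

\section{Lemmas on Spherical Varieties}\label{geometry}

It remains to prove Theorem \ref{infinity}. Let $\bO\subset\bX$ be the open $\bP$-orbit. Since $G$ is Zariski dense in $\bG$, we may assume that the base point lies in $O$. Let $\bS\subset\bP$ be its stabilizer, and let $\bS_M$ be the image of $\bS$ in $\bM$. By tameness $\bS_M^\circ$ is reductive, so $\bZ=\bS_M\bs\bM$ is affine. The map $\bO\to\bZ$ is a homogeneous fibration whose fibers are the $\bU$-orbits. So $\bO$ is affine too.

The complement of $\bH\bP$ in $\bG$ is therefore a divisor, possibly empty. Since $\mathrm{Pic}\,\bG$ is finite, it is the zero set of some $f\in\F[\bG]$. By Proposition \ref{groups}(3), $f$ is an eigenfunction of $\bH\times\bP$.

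Choose non-zero finite dimensional $\bM$-stable subspaces $V_1,\dots,V_n$ which generate $\F[\bZ]$, each with a single $\bA$-weight. After replacing $f$ by a power, $E_i:=fV_i$ lies in $\F[\bG]$. Put $E_0=\F f$. Under right translation $E_i$ is $\bP$-stable, is fixed pointwise by $\bU$, and has a single $\bA$-weight $\chi_i$.

\begin{notation}
Let $W_i$ be the dual of the $\bG$-module generated by $E_i$. It is a right $\bG$-module. We write $w\mapsto\bar w$ for the restriction map $W_i\to E_i^*$. Evaluation of functions gives an equivariant map
$$\bX\to\mathbb P\Big(\bigoplus_iW_i\Big),\qquad y\mapsto[(e_{y,i})_i],$$
with all $e_{y,i}\ne0$. On $\bO$, the map $y\mapsto(\bar e_{y,i}/f(e_{y,0}))_{i\geq1}$ is the projection to $\bZ$ followed by a closed embedding.

Fix norms which are maxima over $\bA$-weight components. We call $y\in X$ \emph{$c$-good} if $\|e_{y,i}\|\le c\|\bar e_{y,i}\|$ for all $i$. Such a point lies in $O$.
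\end{notation}

\begin{lemma}\label{good}
There are a constant $c$ and a finite set $\Omega_0\subset G$ such that, for every $y\in X$, some point of $y\Omega_0$ is $c$-good.
\end{lemma}
\begin{proof}
Given non-zero $w_i\in W_i$, Zariski density provides $g\in G$ with $\overline{w_ig}\ne0$ for all $i$. Now use the compactness of $\prod_i\mathbb P(W_i)(\F)$.
\end{proof}

We will use the following observation. If $\chi_i$ is orthogonal to the roots of a standard Levi subgroup, then the root groups of this Levi subgroup fix $E_i$ pointwise. Indeed, the module which $E_i$ generates under it has all weights $\leq\chi_i$. Its set of weights is stable under a Weyl group which fixes $\chi_i$, so $\chi_i$ is the only weight.

Let $\bQ=\bM_Q\bU_Q\supset\bP$ be the parabolic $\F$-subgroup whose geometric points form the stabilizer of the line $\F f$. It preserves $\bO$. By the observation, the roots of $\bM_Q$ are exactly the roots orthogonal to the dominant weight $\chi_0$.

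\begin{lemma}\label{proper}
For every $c$ there is a compact open subgroup $\Omega_1\subset U_Q$ with the following property. Let $0\neq w\in W_0$ and $g\in Q$ satisfy $\|w\|\le c|f(w)|$ and $\|wg\|\le c|f(wg)|$. Then $g\in\Omega_1\bar g\Omega_1$, where $\bar g\in M_Q$ is the Levi component of $g$.

Moreover, every $w\in W_0\otimes\overline\F$ with $f(w)\neq0$ has a finite stabilizer in $\bU_Q$.
\end{lemma}
\begin{proof}
All implied constants depend only on $c$. By the Cartan decomposition, $g=k_1a^2k_2$ with $a\in A$ and $k_1,k_2$ bounded. Put $w'=wk_1$ and $f'=k_1^{-1}f$. Since $g$ scales $f$, the assumptions give
$$\|w'\|\,\|f'\|\ll|f'(w')|,\qquad\|w'a^2\|\,\|a^{-2}f'\|\ll|f'(w')|.$$
For some weight $\eta$ we have $|f'(w')|\ll\|f'_\eta\|\,\|w'_\eta\|$, and the right side is unchanged when $(w',f')$ is replaced by $(w'a^2,a^{-2}f')$. Therefore
$$\|f'\|\,\|a^{-2}f'\|\ll\|f'_\eta\|\,\|a^{-2}f'_\eta\|\le\|a^{-1}f'\|^2 .$$

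Let $n$ run over fixed representatives of the relative Weyl group. By the Bruhat decomposition, for $k\in G$ the $n\chi_0$-component of $kf$ is non-zero exactly when $k\in nU_Q^-Q$. These open cells cover the compact space $G/Q$. So $\|a^{-1}f'\|\ll\|a^{-1}f'_{n\chi_0}\|$ for some $n$. The last display then yields
$$\|f'\|\ll\|f'_{n\chi_0}\|,\qquad\|a^{-2}f'\|\ll\|a^{-2}f'_{n\chi_0}\| .$$

Thus $k_1^{-1}Q$ and $a^{-2}k_1^{-1}Q$ lie in a fixed compact subset of the cell of $n$. Put $b=n^{-1}a^2n$. We get $k_1^{-1}=nuq_1$, where $q_1\in Q$, $u\in U_Q^-$ and $b^{-1}ub$ are all bounded. Hence $g^{-1}=q_2b^{-1}q_1$, where $q_2=k_2^{-1}n\,b^{-1}ub$ is bounded and lies in $Q$. Separating the Levi and unipotent components of $q_1$ and $q_2$ proves the first statement.

The same proof works over every finite extension $E$ of $\F$. So the stabilizer of $w$ in $\bU_Q(E)$ is compact whenever $w$ is defined over $E$. A unipotent group scheme of positive dimension contains the additive group over some finite extension. This proves the second statement.
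\end{proof}

\begin{lemma}\label{LST}
For $x\in O$, the map $u\mapsto xu$ is an isomorphism from $\bU_Q$ onto the fiber of $\bO\to\bZ$ through $x$. The set $O$ is a finite union of sets $xU_QM$.
\end{lemma}
\begin{proof}
The weight $\chi_i-\chi_0$ occurs in $\F[\bZ]$, so it is trivial on $\bA\cap\bS_M$. This group contains every split torus of $\bS_M$. By Proposition \ref{groups}(1), a multiple of $\chi_i-\chi_0$ extends to a character of $\bM$ trivial on $\bS_M$. It is thus the weight of an invertible function on $\bO$, which must be an eigenfunction of $\bQ$. So every $\chi_i$ is orthogonal to the roots of $\bM_Q$.

Let $\bQ^+$ be generated by $\bU$ and the relative root groups of $\bM_Q$. The quotient $\bQ^+/\bU_Q$ is semisimple. By the observation above, $\bQ^+$ fixes all the $E_i$, so it preserves the fiber $x\bU$. Write $\bS$ now for the stabilizer of $x$ in $\bP$, and $\bS^+$ for its stabilizer in $\bQ^+$. The orbit map $\bU\to x\bU$ is smooth. Hence $\bS^+$ is smooth, and $\bS^+\bU=\bQ^+$.

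The image of $(\bS^+)^\circ$ in $\bQ^+/\bU_Q$ is then transitive on the variety of Borel subgroups, so it is the whole group. The kernel $\bS\cap\bU_Q$ is finite by Lemma \ref{proper}, so $(\bS^+)^\circ$ is semisimple. The kernel lies in $(\bS^+)^\circ$ because $\bS\cap\bU$ is connected. For $p\ne2$, a connected reductive group has no non-trivial normal unipotent subgroup scheme \cite{Va}. So $\bS^+\cong\bQ^+/\bU_Q$, which proves the first statement.

The fibers of $O\to Z$ are thus $U_Q$-orbits. The $M$-orbits on $Z$ inject into $H^1(\F,\bS_M)$. This set is finite: the component group has order prime to $p$, and $H^1$ of a connected reductive group over $\F$ is finite (see \cite[\S4.1]{Con}).
\end{proof}

\begin{lemma}\label{helly}
For every compact open subgroup $\Omega_1\subset U_Q$ there is a larger one $\Omega_2$ with the following property. If a family of cosets $u_\alpha a_\alpha\Omega_1a_\alpha^{-1}$, with $u_\alpha\in U_Q$ and $a_\alpha\in A$, has non-empty pairwise intersections, then the cosets $u_\alpha a_\alpha\Omega_2a_\alpha^{-1}$ have a common point.
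\end{lemma}
\begin{proof}
There is an $A$-stable normal series $U_Q=U_1\supset U_2\supset\cdots$ whose quotients are vector spaces with a single $A$-weight. The quotient maps have continuous $A$-equivariant sections. We use induction on the length of such a series.

Let $\sigma$ be the section for $U_1/U_2$. Enlarge $\Omega_1$ so that its image $\bar\Omega_1$ in $U_1/U_2$ is a lattice and $\sigma(\bar\Omega_1)\subset\Omega_1$. Write $\Omega^\alpha=a_\alpha\Omega_1a_\alpha^{-1}$. The images of the $\Omega^\alpha$ in $U_1/U_2$ are totally ordered by inclusion. So the images of our cosets are nested compact sets, and they have a common point. After a left translation and a change of representatives, all $u_\alpha$ lie in $U_2$.

Write $u_\alpha^{-1}u_\beta=\omega\omega'$ with $\omega\in\Omega^\alpha$ and $\omega'\in\Omega^\beta$. Then $\bar\omega=(\bar\omega')^{-1}$, so $z=\sigma(\bar\omega)$ lies in $\Omega^\alpha\cap\Omega^\beta$. Hence
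$$u_\alpha^{-1}u_\beta=(\omega z^{-1})(z\omega')\in(\Omega^\alpha\cap U_2)(\Omega^\beta\cap U_2).$$
The induction hypothesis for $U_2$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{infinity}}

\begin{proof}[Proof of part (1)]
Identify $\Lambda=X_*(\bA)$ with a cocompact subgroup of $M$, by evaluation at $\varpi$. By Lemmas \ref{good} and \ref{LST}, every point of $X$ is a bounded translate of a $c$-good point $x'ua$. Here $c$ is fixed, $x'$ lies in a finite subset of $O$, $u\in U_Q$ and $a\in\Lambda$.

Fix $x'$, and consider two such points $x'ua$ and $x'u'a'$. Lemma \ref{proper}, applied to $g=a^{-1}u^{-1}u'a'$, shows that $ua\Omega_1a^{-1}$ meets $u'a'\Omega_1a'^{-1}$. By Lemma \ref{helly} there is a single $u_0$ such that $ua\in u_0a\Omega_2$ for all these pairs $(u,a)$. Put $x=x'u_0$. Each of our points is then a bounded translate of $xa$, and $xa$ is $c'$-good for a fixed $c'$.

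Goodness of $xa$ gives lower bounds for the integers $\langle\eta-\chi_i,a\rangle$, where $\eta$ runs over the weights occurring in $e_{x,i}$. By Gordan's lemma, $a$ lies in one of finitely many translates of the finitely generated monoid
$$\Lambda_x=\{\lambda\in\Lambda:\ \langle\eta-\chi_i,\lambda\rangle\ge0\text{ for all these }i,\eta\}.$$
So finitely many sets $x\Lambda_x\Omega$ cover $X$, for a suitable compact $\Omega$.

Let $\bH_x$ be the stabilizer of $x$. Choose a projective compactification $\overline\bG$ to which conjugation extends linearly. Sending $a$ to the closure of $a^{-1}\bH_xa$ defines a map from $\bA$ to the Hilbert scheme of $\overline\bG$. This is the orbit map of a point in a projective space with a linear $\bA$-action. Consider the normal fan of the weight polytope of this point. For each cone of the fan, choose generators $\lambda_1,\dots,\lambda_r$ of its intersection with $\Lambda_x$. These are our data.
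\end{proof}

\begin{proof}[Proof of part (2)]
The $\lambda_i$ lie in one cone of the fan, so the map from $\Gm^r$ to the Hilbert scheme extends to $\Aff^r$. Restricting the universal family to $\bG$, we obtain a closed subscheme $\cL\subset\bG\times\Aff^r$, flat over $\Aff^r$, with the required fibers over $\Gm^r$. By flatness, $\cL$ is integral and is a subgroup scheme. It satisfies $\cL_{tt'}=a(t')^{-1}\cL_ta(t')$ for $t'\in\Gm^r$, which gives the assertion about normalizers.

Since all $\lambda_i$ lie in $\Lambda_x$, the vectors
$$e_i(t)=\chi_i(a(t))^{-1}e_{x,i}\,a(t)$$
are polynomial in $t$, and $\overline{e_i(t)}=\bar e_{x,i}$. The group $\cL_t$ fixes the line through $(e_i(t))_i$, since this holds over $\Gm^r$.

On the open set $\{(g,t):f(e_0(t)g)\ne0\}$ define
$$\rho(g,t)=\big(\overline{e_i(t)g}\,/\,f(e_0(t)g)\big)_{i\ge1}.$$
For $t\in\Gm^r$ this is the image of $xa(t)ga(t)^{-1}$ in $\bZ$. So $\rho$ takes all its values in the closed subvariety $\bZ$. It is $\bP$-equivariant, and the orbit maps $\bP\to\bZ$ are smooth. Hence the fiber $\bY$ of $\rho$ over the image of $x$ is smooth over $\Aff^r$, and
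\begin{equation}\label{trans}
T_1\bY_t+\Lie\bP=\Lie\bG\quad\text{for all }t.
\end{equation}

Consider the multiplication map $\cL\times\bU_Q\to\bY$. By Lemma \ref{LST} it is an isomorphism over $\Gm^r$. In particular the smooth scheme $\bY$ is integral. The map is quasi-finite, because $\cL_t\cap\bU_Q$ fixes $e_0(t)$ and is therefore finite by Lemma \ref{proper}. By Zariski's main theorem it is an open immersion.

It follows that $\cL$ is smooth over $\Aff^r$, and that $T_1\bY_t=\Lie\cL_t\oplus\Lie\bU_Q$. Together with (\ref{trans}), this gives $\Lie\cL_t+\Lie\bP=\Lie\bG$.
\end{proof}

\begin{thebibliography}{DHKM}

\bibitem[AAG]{AAG} A. Aizenbud, N. Avni, D. Gourevitch, \emph{Spherical pairs over close local fields}, Comment. Math. Helv. 87 (2012).

\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).

\bibitem[AGR]{AGR} A. Ash, D. Ginzburg, S. Rallis, \emph{Vanishing periods of cusp forms over modular symbols}, Math. Ann. 296 (1993).

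\bibitem[BZ]{BZ} J. Bernstein, A. Zelevinsky, \emph{Representations of the group $\mathrm{GL}(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[Bor]{Bor} A. Borel, \emph{Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup}, Invent. Math. 35 (1976).

\bibitem[BLV]{BLV} M. Brion, D. Luna, Th. Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986).

\bibitem[Cas]{Cas} W. Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).

\bibitem[Con]{Con} B. Conrad, \emph{Finiteness theorems for algebraic groups over function fields}, Compositio Math. 148 (2012).

\bibitem[CGP]{CGP} B. Conrad, O. Gabber, G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

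\bibitem[Del]{Del} P. Delorme, \emph{Constant term of smooth $H_\psi$-spherical functions on a reductive $p$-adic group}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[GGM]{GGM} O. Gabber, P. Gille, L. Moret-Bailly, \emph{Fibr\'es principaux sur les corps valu\'es hens\'eliens}, Algebraic Geometry 1 (2014).

\bibitem[GL]{GL} W. T. Gan, L. Lomel\'\i, \emph{Globalization of supercuspidal representations over function fields and applications}, J. Eur. Math. Soc. 20 (2018).

\bibitem[Kn]{Kn} F. Knop, \emph{\"Uber Bewertungen, welche unter einer reduktiven Gruppe invariant sind}, Math. Ann. 295 (1993).

\bibitem[KK]{KK} F. Knop, B. Kr\"otz, \emph{Reductive group actions}, arXiv:1604.01005.

\bibitem[KZ]{KZ} F. Knop, V. Zhgoon, \emph{Complexity of actions over perfect fields}, arXiv:2006.11659.

\bibitem[KO]{KO} T. Kobayashi, T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. 248 (2013).

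\bibitem[Me1]{Me1} D. Mezer, \emph{Multiplicity one theorem for $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$ over a local field of positive characteristic}, arXiv preprint, 2019.

\bibitem[Me2]{Me2} D. Mezer, \emph{Multiplicity one theorems over positive characteristic}, arXiv:2010.16112.

\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[Oe]{Oe} J. Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent. Math. 78 (1984).

\bibitem[PS]{PS} D. Prasad, R. Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. 616 (2008).

\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Va]{Va} A. Vasiu, \emph{Normal, unipotent subgroup schemes of reductive groups}, C. R. Math. Acad. Sci. Paris 341 (2005).

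\end{thebibliography}

\end{document}
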